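\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\ov}{\overline}

\title[Hamilton decompositions of regular expanders]
{Hamilton decompositions of regular expanders: a short proof of the K\"uhn--Osthus theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\"uhn and Osthus showed that a large regular digraph of linear degree decomposes into
Hamilton cycles whenever it is a robust outexpander. This settled Kelly's conjecture for
large tournaments. We give a short self-contained proof of their theorem, including the
polynomial time algorithm. It uses neither the regularity lemma nor the blow-up lemma,
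and it assumes no earlier result on Hamilton cycles. The main new ingredient is a sparse
reservoir, arranged along a path, whose regular subdigraphs of nearly full degree all
split into perfect matchings between small sets that are known in advance.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Kelly's conjecture}
A \emph{Hamilton decomposition} of a digraph is a partition of its edge set into directed
Hamilton cycles. A digraph which has one must be \emph{$r$-regular} for some $r$, that is,
all its indegrees and outdegrees must equal~$r$. In 1968 Kelly conjectured that for
tournaments regularity is also sufficient. K\"uhn, Osthus and Treglown~\cite{KOTkelly}
obtained an approximate version, and K\"uhn and Osthus~\cite{KO} then proved the conjecture
for all large tournaments. Their result extends to sufficiently dense \emph{oriented
graphs}, which are digraphs without cycles of length two.

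\begin{theorem}[K\"uhn and Osthus~\cite{KO}]\label{thm:orient}
Let $\eps>0$ and let $n$ be sufficiently large in terms of $\eps$. If $r\ge(3/8+\eps)n$,
then each $r$-regular oriented graph of order $n$ has a Hamilton decomposition.
Hence Kelly's conjecture holds for all large tournaments.
\end{theorem}

\subsection{Robust outexpanders}
The property behind Theorem~\ref{thm:orient} is a form of expansion. Let $G$ be a digraph
of order~$n$. It is a \emph{robust $(\nu,\tau)$-outexpander} if, for each set $S$ of
vertices with $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have $\nu n$ or
more inneighbours in~$S$. The purpose of this paper is to give a short proof of the main
result of~\cite{KO}. That result asserts the following statement for some
$\tau=\tau(\alpha)>0$, and our argument allows us to take $\tau=\alpha/2$.

\begin{theorem}[K\"uhn and Osthus~\cite{KO}]\label{thm:main}
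Let $\alpha>0$ and put $\tau:=\alpha/2$. For each $\nu>0$ there is an $n_0$ with the
following property. If $n\ge n_0$ and $r\ge\alpha n$, then each $r$-regular robust
$(\nu,\tau)$-outexpander of order $n$ has a Hamilton decomposition. For fixed $\alpha$
and $\nu$, a deterministic algorithm finds one in time polynomial in~$n$.
\end{theorem}

Many applications can be found in~\cite{KO,KOII}. The theorem is also an ingredient in the
proof of the $1$-factorization and Hamilton decomposition conjectures for large
graphs~\cite{CKLOT}.

\subsection{Earlier work}
The proof in~\cite{KO} fills most of an $85$-page paper. It uses the regularity lemma,
the blow-up lemma and two earlier theorems on robust outexpanders of linear degree.
The first, due to K\"uhn, Osthus and Treglown~\cite{KOT}, provides a single Hamilton cycle.
The second, due to Osthus and Staden~\cite{OS}, provides an approximate Hamilton
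decomposition in the regular case.

Both of these theorems have since received new proofs. Lo and Patel~\cite{LP} and
DeBiasio~\cite{DeB} proved extensions of the first without the regularity lemma.
Gir\~ao, Granet, K\"uhn, Lo and Osthus~\cite{GGKLO} gave a much shorter proof of the second.
However, the bulk of~\cite{KO} is concerned with passing from an approximate decomposition
to an exact one. We know of no earlier simplification of this part. Later exact results
such as~\cite{CKLOT,Granet} invoke it through the `robust decomposition lemma' of~\cite{KO}.

Our proof uses none of these results. Apart from elementary facts, it needs only K\"onig's
edge-colouring theorem, the max-flow min-cut theorem and the theorem of Erd\H{o}s on
complete partite subgraphs of dense hypergraphs. It does borrow several ideas, and the next
section says where they come from.

\section{A sketch of the proof}\label{sec:sketch}

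\subsection{The overall strategy}
As in~\cite{KO}, we put a sparse part of $G$ aside, cover everything else by Hamilton
cycles, and absorb what is left by switching edges. In our proof, the object to be absorbed
is a perfect matching from a small set $X$ to a disjoint set $Y$ of the same size. For any
such $X$ and $Y$ we construct a subdigraph of bounded degree which, together with an
\emph{arbitrary} perfect matching from $X$ to $Y$, decomposes into three Hamilton cycles.
So we have to ensure that the leftover is a union of such matchings, where the pairs
$(X,Y)$ and the number of matchings for each pair are fixed at the outset.

\subsection{The three steps}
\emph{The reservoir.} We take two random-like partitions $P_1,\dots,P_N$ and
$Q_1,\dots,Q_N$ of $V(G)$ with $|P_i|=|Q_i|$. The reservoir $R$ is a sparse sample of the
edges which go from $P_i$ to $Q_j$ with $|i-j|\le1$. Since consecutive pairs are linked, $R$
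is an expander. It is essential that the indices run along a path rather than a cycle.
Indeed, counting edges across a cut shows that each regular spanning $R'\subseteq R$ has
exactly as many edges from $P_i$ to $Q_{i+1}$ as from $P_{i+1}$ to~$Q_i$. If $R'$ contains
most of $R$, then this identity and one flow argument split $R'$ into perfect matchings
from $P_i\cup P_{i+1}$ to $Q_i\cup Q_{i+1}$. This replaces the chord absorber of~\cite{KO}.
As there are no exceptional vertices, no preprocessing is needed either.

\emph{The covering step.} We cover all edges outside the reservoir and the absorbers by
Hamilton cycles which use only a small part of~$R$. For this we split most of these edges
into path systems by Alon's labelling method for linear arboricity
(see~\cite{Alon} and~\cite[Chapter~5]{AS}). We then complete the path systems with reserved
edges, as was done in~\cite{FLS,GGKLO}. Our tool for the completion is a repair lemma, which
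removes any unwanted edge from a Hamilton cycle by exchanging a bounded number of edges.
One can view it as a bounded-size version of the shifted walks of~\cite{KKO}. It supplies
all the Hamilton cycles that we need before the final switches.

\emph{The absorbers.} These are a condensed form of the cycle absorber and the parity
switcher in~\cite[Section~10]{KO}. From there we take the switches between consecutive
paths, the order of the switches on an auxiliary cycle, and the use of $K_{2,3}$ to overcome
a parity obstruction. Paths joined by switches also occur in the sorters of H\"aggkvist and
Thomason~\cite{HT} and in the Hamilton routers of Bowtell, Montgomery, M\"uyesser and
Pokrovskiy (see~\cite[Section~4]{Mu}). Since $X$ and $Y$ are small, we can choose all our
switches greedily.

Sections~\ref{sec:tools} and~\ref{sec:exp} contain notation and basic facts, and
Section~\ref{sec:repair} contains the repair lemma. The covering step, the reservoir and
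the absorbers are treated in Sections~\ref{sec:cover}, \ref{sec:res} and~\ref{sec:abs}.
We combine them in Section~\ref{sec:proof} to obtain Theorem~\ref{thm:main}, and we prove
Theorem~\ref{thm:orient} in Section~\ref{sec:orient}.

\section{Notation and tools}\label{sec:tools}

\subsection{Notation}
Throughout, $V$ is a set of $n$ vertices and $\ov S:=V\setminus S$. Digraphs have vertex
set $V$, apart from individual paths, cycles and switches. They have no parallel edges,
and no loops unless we say so, but they may contain both $xy$ and~$yx$. The edge $xy$ has
\emph{tail} $x$ and \emph{head}~$y$. We write $e_D(S,T)$ for the number of edges of $D$ with
tail in $S$ and head in $T$, and $D\setminus D'$ for the result of deleting the edges of $D'$
from~$D$. The \emph{semidegrees} of $D$ are its indegrees and outdegrees, and $\Delta^0(D)$
is the largest of them.

Paths and cycles in digraphs are directed. A \emph{path system} is a union of
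vertex-disjoint paths covering $V$, where single vertices count as paths. A \emph{matching}
is a set of vertex-disjoint edges. A \emph{tour} is a Hamilton cycle of the complete
digraph on~$V$.

The bipartite graph $B(D)$ has two copies $V^+$ and $V^-$ of $V$ as its classes, and it has
an edge $x^+y^-$ for each edge $xy$ of~$D$. Its subgraph induced by $S^+\cup T^-$ is denoted
by $D[S,T]$.

We write $x=y\pm z$ for $|x-y|\le z$. An assumption $a\ll b$ means that $a$ is positive and
sufficiently small in terms of~$b$. Longer hierarchies are read from right to left. The
symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with all other constants fixed.

\subsection{Two classical results}
K\"onig's theorem states that the edges of a bipartite graph of maximum degree at most $q$
can be partitioned into $q$ matchings. If the graph is $q$-regular, these matchings are
perfect. We also need the following result.

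\begin{theorem}[Erd\H{o}s~\cite{Erdos}]\label{thm:box}
Let $1/n\ll\rho,1/k$. Let $I_1,\dots,I_k\subseteq V$ be disjoint and let
$\mathcal T\subseteq I_1\times\dots\times I_k$ have size at least $\rho n^k$. Then there are
sets $S_i\subseteq I_i$ of size three with $S_1\times\dots\times S_k\subseteq\mathcal T$.
\end{theorem}

\subsection{Random choices and their derandomization}
We will give random labels to vertices and random colours to edges. These choices are
independent, and each is uniform on a set of bounded size. For a bounded $k\ge1$, a
\emph{$k$-count} is a sum $Z=\sum_{\mathbf v\in V^k}Z_{\mathbf v}$ of $0/1$ variables of the
following kind. Each $Z_{\mathbf v}$ is a given function of a bounded set of the choices,
and these sets are disjoint for any two tuples without a common vertex.

\begin{lemma}\label{lem:random}
Given $O(n^2)$ counts, one can find in polynomial time an outcome in which each
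$k$-count $Z$ among them equals $\ex Z+o(n^k)$.
\end{lemma}

\begin{proof}
Expand $\ex(Z-\ex Z)^6$ as a sum over sequences of six tuples. A term is zero if one of its
tuples shares no vertex with the other five. In every other term the six tuples contain at
most $6k-3$ different vertices. So $\ex(Z-\ex Z)^6=O(n^{6k-3})$. Let $\Phi$ be the sum of
$((Z-\ex Z)/n^k)^6$ over all the given counts. Then $\ex\Phi=O(1/n)$, and any outcome with
$\Phi\le\ex\Phi$ is as required. To find one, fix the choices one at a time without
increasing the conditional expectation of~$\Phi$. This takes polynomial time, since $\Phi$ is
a sum of polynomially many terms which each depend on boundedly many choices.
\end{proof}

\section{Expanders}\label{sec:exp}

It will be convenient to express expansion in terms of cuts. A bipartite graph with two
classes of size $m$ is \emph{$c$-cut-dense} if each set $U$ of at most $m$ vertices sends at
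least $cm|U|$ edges to its complement. In particular, its minimum degree is at least~$cm$.
A digraph $D$ is a \emph{$c$-expander} if $B(D)$ is $c$-cut-dense and any two semidegrees of
$D$ differ by at most $c^2n/8$. Loops are allowed in this definition and in
Lemma~\ref{lem:walks}.

If we delete at most $\theta m$ edges at each vertex of a $c$-cut-dense graph, then what
remains is $(c-\theta)$-cut-dense. This gives the following.

\begin{obs}\label{obs:delete}
Suppose that $B(D)$ is $2c$-cut-dense and that the semidegrees of $D$ differ by at most
$c^2n/16$. If $\Delta^0(D')\le c^2n/16$, then $D\setminus D'$ is a $c$-expander.
\end{obs}

The three lemmas in this section are variants of standard arguments
(compare~\cite[Sections~5 and~7]{KO} and~\cite[Section~3]{DeB}). The first is our only use
of robust outexpansion.

\begin{lemma}\label{lem:robust}
If $G$ is a robust $(\nu,\alpha/2)$-outexpander whose semidegrees are all at least
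$\alpha n$, then $B(G)$ is $c$-cut-dense for $c:=\min\{\nu^2,\alpha/4\}$.
\end{lemma}

\begin{proof}
Consider a cut with sides $U=S^+\cup T^-$ and $U'=\ov S^{\,+}\cup\ov T^{\,-}$. By exchanging
the sides we may assume that $|T|\le|S|$. It suffices to show that
$e_G(S,\ov T)\ge cn\min\{|U|,|U'|\}$. If $|S|<\alpha n/2$, then each of the $|S|\ge|U|/2$
vertices in $S$ has at least $\alpha n/2$ outneighbours in~$\ov T$. If $|S|>(1-\alpha/2)n$,
then each of the $|\ov T|\ge|U'|/2$ vertices in $\ov T$ has at least $\alpha n/2$
inneighbours in~$S$. Otherwise at least $\nu n$ vertices in $\ov T$ have $\nu n$ or more
inneighbours in $S$, and so $e_G(S,\ov T)\ge\nu^2n^2$.
\end{proof}

Next we show that any two vertices are joined by many walks of bounded length.

\begin{lemma}\label{lem:walks}
Let $\beta:=c^2/8$, let $\ell\ge1/\beta$ and let $D_1,\dots,D_\ell$ be $c$-expanders on~$V$.
For all $x,y\in V$ there are at least $(\beta n)^{\ell-1}$ sequences
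$x=v_0,v_1,\dots,v_\ell=y$ such that $v_{i-1}v_i\in E(D_i)$ for all~$i$.
\end{lemma}

\begin{proof}
Let $D$ be a $c$-expander, let $|S|\ge cn$, and let $T=T_D(S)$ be the set of vertices with at
least $\beta n$ inneighbours in~$S$. We claim that $T=V$ or $|T|\ge|S|+\beta n$. If
$|S|>(1-c/2)n$, then $T=V$ since all indegrees are at least~$cn$. Otherwise $S^+\cup T^-$ and
its complement both have size at least $cn/2$. Since $e_D(S,\ov T)\le\beta n^2$, we obtain
\begin{align*}
4\beta n^2&\le e_D(S,\ov T)+e_D(\ov S,T)=2e_D(S,\ov T)+e_D(V,T)-e_D(S,V)\\
&\le2\beta n^2+\Delta^0(D)(|T|-|S|)+\beta n^2.
\end{align*}
As $\Delta^0(D)\le n$, the claim follows.

Let $S_1$ be the outneighbourhood of $x$ in $D_1$ and put $S_i:=T_{D_i}(S_{i-1})$ for
$i\ge2$. By the claim, $S_\ell=V$. So we can choose $v_{\ell-1},\dots,v_1$ in this order,
with at least $\beta n$ possibilities for each $v_i\in S_i$.
\end{proof}

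Finally, a cut-dense graph can be divided into two comparable parts with precise control
over the degrees. For a function $f$ on the vertices we write $f(S):=\sum_{v\in S}f(v)$.

\begin{lemma}\label{lem:flow}
Let $B$ be a $c$-cut-dense graph with classes $P,Q$ of size $m$, and let
$1/3\le\lambda\le2/3$. Let $f\colon P\cup Q\to\mathbb Z$ satisfy $f(P)=f(Q)$ and
$f(v)=\lambda d_B(v)\pm cm/3$ for all~$v$. Then $B$ has a spanning subgraph in which each
vertex $v$ has degree~$f(v)$.
\end{lemma}

\begin{proof}
Note that $f\ge0$. Direct the edges of $B$ towards $Q$ and give them capacity one. Join a
source to each $v\in P$, and each $v\in Q$ to a sink, with capacity~$f(v)$. We need an
integral flow of value~$f(P)$. By the max-flow min-cut theorem, it exists if
$f(S)-f(T)\le e_B(S,Q\setminus T)$ for all $S\subseteq P$ and $T\subseteq Q$.

Put $a:=e_B(S,Q\setminus T)$, $b:=e_B(P\setminus S,T)$ and $g:=f-\lambda d_B$. As
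$g(P)=g(Q)$, we have $g(S)-g(T)=g(Q\setminus T)-g(P\setminus S)$. Hence
\[
g(S)-g(T)\le\frac{cm}{3}\min\{|S|+|T|,\,2m-|S|-|T|\}\le\frac{a+b}{3}.
\]
Since $d_B(S)-d_B(T)=a-b$, it follows that $f(S)-f(T)\le\lambda(a-b)+(a+b)/3\le a$.
\end{proof}

\section{Repairing Hamilton cycles}\label{sec:repair}

The next lemma removes a given edge from a tour by bringing in a bounded number of edges of
an expander~$D$. The tour need not be related to $D$ in any way.

\begin{lemma}\label{lem:repair}
Let $1/n\ll\eps\ll c$ and let $D$ be a $c$-expander. Let $C$ be a tour, let $e\in E(C)$ and
let $\Pi\subseteq E(C)\setminus\{e\}$ have size at most $\eps n$. Then there is a tour
$C'\subseteq C\cup D$ which contains $\Pi$, avoids $e$ and has at most $1/\eps$ edges
outside~$C$.
\end{lemma}

\begin{proof}
Put $\beta:=c^2/8$, $\ell:=\lceil1/\beta\rceil$ and $k:=2\ell$. Write $v^*$ for the successor
of $v$ on $C$, and let $e=xx^*$. Define a digraph $A$, possibly with loops, by letting
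$uv\in E(A)$ if and only if $uv^*\in E(D)$. Then $B(A)$ is isomorphic to $B(D)$, so $A$ is a
$c$-expander. Call $(v_1,\dots,v_k)\in V^k$ \emph{good} if $v_1v_2\dots v_kv_1$ is a closed
walk in $A$ and $xv_1,v_{\ell+1}x\in E(A)$. By choosing $v_1$ and $v_{\ell+1}$ first and then
applying Lemma~\ref{lem:walks} twice, we see that there are at least $(\beta n)^k$ good
tuples.

Divide the vertices of the path $C-e$ into $\lceil1/\eps\rceil$ intervals of size at most
$2\eps n$. Discard every good tuple which contains $x$, contains the tail of an edge in
$\Pi$, or has two entries in the same interval. This removes at most
$2k^2\eps n^k\le(\beta n)^k/2$ tuples. So there are distinct intervals $I_1,\dots,I_k$ whose
product contains at least $\frac12(\beta n/\lceil1/\eps\rceil)^k$ of the remaining good
tuples. Theorem~\ref{thm:box} gives sets $S_i\subseteq I_i$ of size three whose product
consists entirely of such tuples. Remove one vertex from each $S_i$ with $i>\ell+1$, and put
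$S_0:=\{x\}$ and $S:=S_0\cup\dots\cup S_k$.

Call a pair $(u,v)\in S_i\times S_j$ \emph{admissible} if $(i,j)$ is one of
\[
(1,2),\ (2,3),\ \dots,\ (k-1,k),\ (k,1),\ (0,1),\ (\ell+1,0).
\]
In this case $uv^*\in E(D)$. Call a permutation $\sigma$ of $S$ admissible if all the pairs
$(u,\sigma(u))$ are admissible. Such a permutation exists: take one cycle through
$S_0,S_1,\dots,S_{\ell+1}$ and two cycles through $S_1,\dots,S_k$. For an admissible
$\sigma$, let $C_\sigma$ arise from $C$ by replacing $uu^*$ with $u\sigma(u)^*$ for each
$u\in S$. Then $C_\sigma$ is a $1$-regular subdigraph of $C\cup D$. It contains $\Pi$, avoids
$e$ and has at most $|S|\le3k\le1/\eps$ edges outside~$C$. Choose $\sigma$ so that $C_\sigma$
has as few cycles as possible. We will show that it has only one.

Fix $i\ge1$. If $u,w\in S_i$ were on different cycles of $C_\sigma$, then interchanging
$\sigma(u)$ and $\sigma(w)$ would merge these cycles and keep $\sigma$ admissible. So $S_i$
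lies on a single cycle. Interchanging two preimages instead shows that
$\{v^*:v\in S_i\}$ lies on a single cycle too. Now let $v$ and $w$ be the first two vertices
of $S_i$ along $C-e$. No vertex between them belongs to $S$, because the intervals
$I_1,\dots,I_k$ are distinct and $x$ is the last vertex of $C-e$. So the subpath of $C$ from
$v^*$ to $w$ survives in $C_\sigma$, and the two cycles above are the same.

It follows that $u$ and $u^*$ lie on the same cycle of $C_\sigma$ for every $u\ne x$. Since
$C-e$ is a spanning path, $C_\sigma$ is a tour.
\end{proof}

Repeated repairs yield Hamilton cycles through prescribed edges in a prescribed order.

\begin{cor}\label{cor:order}
Let $1/n\ll\eps\ll c$ and let $D$ be a $c$-expander. Let $e_1,\dots,e_s$ be vertex-disjoint
edges of the complete digraph on $V$, where $0\le s\le\eps n$. Then some tour traverses
$e_1,\dots,e_s$ in this cyclic order and has all its other edges in~$D$.
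\end{cor}

\begin{proof}
Put $\beta:=c^2/8$ and $\ell:=\lceil1/\beta\rceil$. For $i=1,\dots,s-1$ in turn, join the
head of $e_i$ to the tail of $e_{i+1}$ by a path of length $\ell$ in $D$ whose interior
avoids all the $e_j$ and all the earlier paths. This is possible because
Lemma~\ref{lem:walks} offers $(\beta n)^{\ell-1}$ walks, of which at most
$\ell(\ell+1)\eps n^{\ell-1}$ use a forbidden vertex and $O(n^{\ell-2})$ repeat a vertex.
We obtain a path $P$ with at most $(\ell+1)\eps n$ edges. Extend $P$ to an arbitrary tour.
As long as the tour has an edge $e$ outside $P\cup D$, apply Lemma~\ref{lem:repair} to it,
with $\Pi:=E(P)$ and with $(\ell+1)\eps$ in place of~$\eps$. Each application reduces the
number of such edges.
\end{proof}

\section{The covering step}\label{sec:cover}

We now show that any almost regular expander $R$ inside a regular digraph can be used to
cover all the other edges, and that this takes only a small part of~$R$.

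\begin{lemma}\label{lem:cover}
Let $1/n\ll\delta\ll\eta\ll c$. Let $G$ be a regular digraph and let $R\subseteq G$ be such
that $B(R)$ is $2c$-cut-dense and all semidegrees of $R$ lie in $[d,d+\delta n]$. Let $s$ be
an integer with $d-2\eta n\le s\le d-\eta n$. Then $G$ contains edge-disjoint Hamilton cycles
whose removal leaves an $s$-regular subdigraph of~$R$.
\end{lemma}

\begin{proof}
Let $r$ be the degree of $G$, and put $H:=G\setminus R$ and $h:=r-d$. All semidegrees of $H$
lie in $[h-\delta n,h]$. We have to cover $H$ by exactly $r-s$ edge-disjoint Hamilton cycles
of~$G$.

\medskip\noindent
\textbf{Claim 1.} \emph{$H$ contains edge-disjoint path systems $F_1,\dots,F_g$ with
$g\le h+\delta n$ which together miss at most $3\delta n$ outedges and at most $3\delta n$
inedges at each vertex.}

\smallskip\noindent
Choose a prime $p$ with $1/\delta\le p\le2/\delta$ and put
$q:=\lfloor(h+\delta n)/p\rfloor$. By Lemma~\ref{lem:random} there is a labelling
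$\phi\colon V\to\mathbb Z_p$ such that in $H$ each vertex has at most $q$ outneighbours and
at most $q$ inneighbours with any given label. Let $H_a$ consist of the edges $xy$ of $H$ with
$\phi(y)-\phi(x)=a$. Thus $\Delta^0(H_a)\le q$. For each $a\ne0$, apply K\"onig's theorem to
$B(H_a)$ to split $H_a$ into digraphs $H_{a,1},\dots,H_{a,q}$ with semidegrees at most one.
Delete from $H_{a,j}$ all edges whose tail has label $j$ modulo~$p$. Every cycle in $H_a$
contains all the labels, so this leaves a path system. We obtain $g:=(p-1)q$ path systems.
They miss at most $q+(p-1)\lceil q/p\rceil\le2q+p\le3\delta n$ outedges at each vertex. The
same bound holds for inedges, since all inneighbours of a vertex in $H_a$ have the same
label. This proves Claim~1.

\medskip
By Claim~1, each vertex has an outedge in at least $h-4\delta n$ of the $F_i$, and likewise
for inedges. Hence $g\ge h-4\delta n$. Moreover, each vertex lacks an outedge in at most
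$5\delta n$ of the $F_i$ and lacks an inedge in at most $5\delta n$ of them. So if $F_i$
consists of $m_i$ paths, then $\sum_im_i\le5\delta n^2$.

\medskip\noindent
\textbf{Claim 2.} \emph{There are edge-disjoint Hamilton cycles $C_i\subseteq F_i\cup R$, for
$i=1,\dots,g$, which together use at most $2\sqrt\delta n$ edges of $R$ at each vertex.}

\smallskip\noindent
We choose the cycles in turn. The \emph{load} of a vertex is the number of edges of $R$ at
this vertex which have been used so far. A vertex is \emph{heavy} if its load is at least
$\sqrt\delta n$. We will ensure that
\begin{itemize}
\item[(a)] $C_i$ has at most $2m_i/\eta$ edges in $R$;
\item[(b)] $C_i$ contains every edge of $F_i$ which is incident to a vertex that is already
heavy.
\end{itemize}
Suppose that (a) and (b) hold for the cycles chosen so far. By (a), the loads sum to at most
$20\delta n^2/\eta$, so at most $20\sqrt\delta n/\eta\le\eta n/2$ vertices are heavy. By (b),
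the load of a heavy vertex grows only when it lacks an outedge or an inedge in the current
path system. So every load is at most $\sqrt\delta n+2+10\delta n\le2\sqrt\delta n$. In
particular, the unused part $D$ of $R$ is a $c$-expander by Observation~\ref{obs:delete}.

To find the next cycle $C_i$, let $\Pi$ be the set of edges named in (b). Then
$|\Pi|\le\eta n$. Add $m_i$ edges of the complete digraph to $F_i$ to form a tour. After at
most $m_i$ applications of Lemma~\ref{lem:repair}, with $\eta$ in place of $\eps$, we reach a
tour $C_i\subseteq F_i\cup D$ which contains~$\Pi$. It has at most $m_i+m_i/\eta$ edges
outside $F_i$, so it satisfies (a) and~(b). This proves Claim~2.

\medskip
Let $H':=H\setminus(C_1\cup\dots\cup C_g)$. If $C_i$ omits an edge $xy$ of $F_i$, then it uses
an edge of $R$ to leave $x$ and an edge of $R$ to enter~$y$. So the two claims give
$\Delta^0(H')\le3\delta n+2\sqrt\delta n\le3\sqrt\delta n$. Split $H'$ greedily into at most
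$12\sqrt\delta n$ matchings, and split each of these into at most $1/\eta$ matchings of size
at most~$\eta n$. This gives at most $\eta n/2$ matchings. Our bounds on $s$ and $g$ imply
that $\eta n/2\le r-s-g\le3\eta n$. So after adding empty matchings we have exactly $r-s-g$ of
them. Use Corollary~\ref{cor:order} to extend these matchings one after another to Hamilton
cycles, by means of unused edges of~$R$. No semidegree of $R$ drops by more than $4\eta n$ in
total, so the unused part of $R$ remains a $c$-expander throughout. Together with
$C_1,\dots,C_g$, these cycles are as required.
\end{proof}

\section{The reservoir}\label{sec:res}

\subsection{Definition of the reservoir}
For $1\le i,j\le N$ define weights $w_{ij}$ as follows. Put $w_{11}=w_{NN}:=3$ and
$w_{ii}:=2$ for $1<i<N$. Put $w_{ij}:=1$ if $|i-j|=1$ and $w_{ij}:=0$ if $|i-j|>1$. Every row
and every column of $(w_{ij})$ sums to~$4$.

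A \emph{reservoir with parameters $(N,u,\gamma,\delta)$} is a digraph $R$ together with two
partitions $P_1,\dots,P_N$ and $Q_1,\dots,Q_N$ of $V$ which satisfy the following conditions.
\begin{itemize}
\item[(R1)] $|P_i|=|Q_i|=n/N\pm1$ for all $i$, and $P_i\cap Q_j=\emptyset$ if $|i-j|\le1$.
\item[(R2)] If $|i-j|>1$, then $R[P_i,Q_j]$ has no edges. Otherwise all its degrees are
$w_{ij}u\pm\delta n$.
\item[(R3)] $B(R)$ and all the graphs $R[P_i,Q_i]$ are $2\gamma$-cut-dense.
\end{itemize}
By (R2), all semidegrees of $R$ are $4u\pm3\delta n$. Let $P_0$, $Q_0$, $P_{N+1}$ and
$Q_{N+1}$ be empty. The \emph{cells} of $R$ are the pairs $(X_i,Y_i)$ given by
\[
X_i:=P_i\cup P_{i+1}\quad\text{and}\quad Y_i:=Q_i\cup Q_{i+1}\qquad(0\le i\le N).
\]
By (R1), $X_i$ and $Y_i$ are disjoint and have the same size. Each vertex lies in exactly two
of the $X_i$ and in exactly two of the~$Y_i$.

\subsection{Using the reservoir}
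The next lemma is the heart of the proof. Whatever Lemma~\ref{lem:cover} leaves of $R$, it
splits into matchings of the same predetermined types.

\begin{lemma}\label{lem:split}
Let $1/n\ll\delta\ll\eta\ll\gamma,1/N$. Let $R$ be a reservoir with parameters
$(N,u,\gamma,\delta)$ and let $t=2u\pm2\eta n$ be an integer. Then each $2t$-regular digraph
$R'\subseteq R$ decomposes into matchings $M_{i,j}$, for $0\le i\le N$ and $1\le j\le t$,
such that $M_{i,j}$ is a perfect matching from $X_i$ to~$Y_i$.
\end{lemma}

\begin{proof}
We work in $B(R')$. By (R2), it is the edge-disjoint union of the graphs
\[
B_i:=R'[P_i,Q_i]\quad(1\le i\le N),\qquad
L_i:=R'[P_i,Q_{i+1}]\cup R'[P_{i+1},Q_i]\quad(0\le i\le N).
\]
Here $L_0$ and $L_N$ have no edges. We have
$\Delta^0(R\setminus R')\le4u+3\delta n-2t\le5\eta n$. So all degrees in $R'[P_i,Q_j]$ are
$w_{ij}u\pm6\eta n$, and each $B_i$ is $\gamma$-cut-dense.

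Fix $1\le i\le N$, and put $S:=P_1\cup\dots\cup P_i$ and $T:=Q_1\cup\dots\cup Q_i$. Since $R'$
is regular and $|S|=|T|$, we have $e_{R'}(S,\ov T)=e_{R'}(\ov S,T)$. By (R2), this says that
\begin{equation}\label{eq:balance}
e_{R'}(P_i,Q_{i+1})=e_{R'}(P_{i+1},Q_i).
\end{equation}
For each vertex $v$ of $B_i$ put $f(v):=t-d_{L_i}(v)$. By~\eqref{eq:balance}, $f$ has the
same sum on both classes of~$B_i$. If $i<N$ then $f(v)=u\pm8\eta n$, and if $i=N$ then
$f(v)=2u\pm2\eta n$. Let $\lambda$ be $1/3$, $1/2$ or $2/3$ according as $i=1$, $1<i<N$ or
$i=N$. In each case
\[
|f(v)-\lambda d_{B_i}(v)|\le12\eta n\le\gamma|P_i|/3.
\]
So Lemma~\ref{lem:flow} gives a subgraph $B'_i$ of $B_i$ with degrees $t-d_{L_i}(v)$. Since
$d_{L_{i-1}}(v)+d_{B_i}(v)+d_{L_i}(v)=2t$, the graph $B''_i:=B_i\setminus B'_i$ has degrees
$t-d_{L_{i-1}}(v)$.

Let $B'_0$ and $B''_{N+1}$ be empty. For $0\le i\le N$, the graph
$B'_i\cup L_i\cup B''_{i+1}$ is $t$-regular and has classes $X_i^+$ and~$Y_i^-$. These graphs
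decompose $B(R')$, and K\"onig's theorem splits each of them into $t$ perfect matchings.
\end{proof}

\subsection{Finding the reservoir}
We obtain the reservoir by sampling. To verify (R3) we count paths, so that only
polynomially many quantities have to be controlled.

\begin{lemma}\label{lem:findres}
Let $1/n\ll\delta\ll\gamma\ll1/N\ll c$, where $N$ is even. Then each $r$-regular $c$-expander
$G$ contains a reservoir with parameters $(N,u,\gamma,\delta)$, where $u:=r/N^2$.
\end{lemma}

\begin{proof}
For $x,y\in V$, an \emph{$xy$-zigzag} is a path $x^+v_1^-v_2^+\dots v_N^+y^-$ in $B(G)$ such
that $v_1,\dots,v_N$ are distinct vertices of $V\setminus\{x,y\}$. Put $\beta:=c^2/8$ and
$\rho:=\beta^N/(4N^{2N+1})$. Apply Lemma~\ref{lem:walks} with $\ell=N+1$, where the $D_i$ are
alternately $G$ and its reverse. This shows that there are at least $(\beta n)^N/2$ zigzags
for each pair $x,y$.

Give each vertex a random label in $\mathbb Z_N$ and each edge of $G$ a random colour in
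$\{1,\dots,N\}$. Let $V_a$ be the set of vertices with label~$a$. By Lemma~\ref{lem:random}
there is an outcome with the following properties. (The quantities in (a) and (b) are
$1$-counts, and those in (c) are $N$-counts.)
\begin{itemize}
\item[(a)] $|V_a|=n/N+o(n)$ for each~$a$.
\item[(b)] In each colour, each vertex sends $u+o(n)$ edges to each $V_a$ and receives
$u+o(n)$ edges from each~$V_a$.
\item[(c)] For all $x,y\in V$ and all labels $a_1,\dots,a_N$, at least $(2\rho-o(1))n^N$ of
the $xy$-zigzags use only colour~$1$ and satisfy $v_h\in V_{a_h}$ for all~$h$.
\end{itemize}
Place the vertices around a circle so that $V_1,\dots,V_N$ are consecutive arcs. Starting
where $V_1$ starts, cut the circle into arcs $P_1,\dots,P_N$ of size $n/N\pm1$. Let $Q_i$ be
the arc obtained by rotating $P_i$ through $\lfloor n/2\rfloor$ places. Then (R1) holds. By
(a), $P_i$ differs from $V_i$ in $o(n)$ vertices, and $Q_i$ differs from $V_{i+N/2}$ in $o(n)$
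vertices. For all $i$ and $j$, let $R$ contain those edges of $G$ from $P_i$ to $Q_j$ whose
colour is at most~$w_{ij}$. Then (R2) follows from~(b).

It remains to check (R3). Given $x\in P_i$ and $y\in Q_j$, choose a sequence
$i=i_0,i_1,\dots,i_{N+1}=j$ in $\{1,\dots,N\}$ whose consecutive terms differ by at most one.
If $i=j$, take the constant sequence. By (c), at least $\rho n^N$ of the $xy$-zigzags use only
colour~$1$ and have $v_h\in P_{i_h}$ for even $h$ and $v_h\in Q_{i_h}$ for odd~$h$. These
zigzags lie in $B(R)$, and if $i=j$ they lie in $R[P_i,Q_i]$.

Now let $B$ be one of the graphs in (R3), and let $m$ be the size of its classes. We have
shown that any two vertices in opposite classes of $B$ are joined in $B$ by at least
$\rho m^N$ paths of length $N+1$. Let $U$ consist of $a$ vertices from one class and $b$ from
the other, where $a+b\le m$. Then $U$ separates $a(m-b)+b(m-a)\ge m|U|/2$ such pairs of
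vertices. Each path joining one of these pairs has an edge which leaves $U$, and each edge
lies on at most $(N+1)m^N$ paths of length $N+1$. So at least
$\rho m|U|/(2N+2)\ge2\gamma m|U|$ edges leave~$U$.
\end{proof}

\section{Absorbing a matching via switches}\label{sec:abs}

Let $X,Y\subseteq V$ be disjoint nonempty sets of equal size. An \emph{$(X,Y)$-absorber} is a
digraph $A$ with the following properties.
\begin{itemize}
\item[(A1)] The vertices in $X$ have outdegree two and those in $Y$ have indegree two. All
other semidegrees of $A$ equal three.
\item[(A2)] If $M$ is any perfect matching from $X$ to $Y$ which is edge-disjoint from $A$,
then $A\cup M$ has a Hamilton decomposition.
\end{itemize}
To \emph{cross} two vertex-disjoint edges $az$ and $bz'$ of a $1$-regular digraph means to
replace them with $az'$ and~$bz$. If the two edges lie on different cycles, then crossing them
merges these cycles into one. We will also need to cross edges of a tour without breaking it.

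\begin{obs}\label{obs:cross}
Suppose that a tour traverses the vertex-disjoint edges $e_1,\dots,e_k,f_1,\dots,f_k$ in this
cyclic order, where $k$ is even. If we cross $e_i$ and $f_i$ for all $i$, then we again obtain
a tour.
\end{obs}

\begin{proof}
We may assume that $k>0$. Deleting the $2k$ edges leaves $2k$ paths $T_h$, which we index by
$\mathbb Z_{2k}$ in their cyclic order. After the crossings, $T_h$ is followed by
$T_{h+k+1}$. Since $k$ is even, $k+1$ is coprime to~$2k$.
\end{proof}

\begin{lemma}\label{lem:abs}
Let $1/n\ll\eps\ll c$. Let $G$ be a regular digraph such that $B(G)$ is $2c$-cut-dense, and
let $G'\subseteq G$ satisfy $\Delta^0(G')\le\eps n$. If $X,Y\subseteq V$ are disjoint sets of
size $m$, where $1\le m\le\eps n$, then $G\setminus G'$ contains an $(X,Y)$-absorber.
\end{lemma}

\begin{proof}
For $i=1,\dots,m$ we choose two vertices $a_i,b_i$ with three common outneighbours
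$z_i^0,z_i^1,z_i^2$ in $G\setminus G'$, so that all these $5m$ vertices are distinct and lie
outside $X\cup Y$. This can be done greedily. Indeed, at each stage at least $n/2$ vertices
are available, and each of them has at least $cn$ available outneighbours. Since
$\frac n2\binom{cn}{3}>\binom n3$, two of them share a triple of such outneighbours.

Reading upper indices modulo $3$, put
\[
e_i^j:=a_iz_i^j\quad\text{and}\quad f_i^j:=b_iz_i^{j+1}\qquad(1\le i<m,\ j=0,1,2).
\]
For $i=m$ we use only four edges, namely
\[
e_m^1:=a_mz_m^1,\qquad f_m^1:=b_mz_m^2,\qquad e_m^2:=a_mz_m^2,\qquad f_m^2:=b_mz_m^1.
\]
The edges with lower index $i$ form the $i$th \emph{switch}. It is an oriented $K_{2,3}$ if
$i<m$ and an oriented $K_{2,2}$ if $i=m$. In both cases it has the following property.
\begin{itemize}
\item[$(*)$] If we cross each of the pairs $e_i^j,f_i^j$ in the $i$th switch, then the new
pairs again partition the edges of this switch.
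\end{itemize}

Write $X=\{x_1,\dots,x_m\}$ and $Y=\{y_1,\dots,y_m\}$. We choose three tours $C^0,C^1,C^2$
which traverse the following edges in the given cyclic order:
\begin{align*}
C^0&:\quad x_1y_1,\ e_1^0,\quad x_2y_2,\ f_1^0,\ e_2^0,\quad x_3y_3,\ f_2^0,\ e_3^0,\quad
\dots,\quad x_my_m,\ f_{m-1}^0;\\
C^j&:\quad e_1^j,\dots,e_m^j,\ f_1^j,\dots,f_m^j\qquad(j=1,2).
\end{align*}
The pairs $x_iy_i$ need not be edges of~$G$. The unlisted edges of each tour are taken from
what remains of $G\setminus G'$ after deleting the edges of the switches and of the earlier
tours. This digraph is a $c$-expander by Observation~\ref{obs:delete}, so the tours exist by
Corollary~\ref{cor:order}, with $3\eps$ in place of~$\eps$.

Let $W$ arise from $C^0$ by deleting $x_1y_1,\dots,x_my_m$. Then $W$ is a path system
consisting of paths $W_1,\dots,W_m$ from $Y$ to $X$, where $W_i$ starts at~$y_i$. For $i<m$ the
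edge $e_i^0$ lies on $W_i$ and $f_i^0$ lies on~$W_{i+1}$. Put $A:=W\cup C^1\cup C^2$. Then
$A\subseteq G\setminus G'$ and (A1) holds.

To prove (A2), consider the $1$-regular digraph $W\cup M$. For $i=1,\dots,m-1$ in turn, cross
$e_i^0$ and $f_i^0$ if they currently lie on different cycles, and do nothing otherwise. These
steps only ever merge cycles. So from step $i$ onwards, all vertices of $W_i$ and $W_{i+1}$
lie on one cycle, and we end up with a tour. Let $I$ be the set of indices at which we
crossed, and let $J$ be whichever of $I$ and $I\cup\{m\}$ has even size. For $j=1,2$ and all
$i\in J$, cross $e_i^j$ and $f_i^j$ in~$C^j$. By Observation~\ref{obs:cross} this gives two
more tours. In each switch we have crossed either all the pairs or none of them. So by $(*)$
our three tours decompose $A\cup M$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Lemma~\ref{lem:robust}, Theorem~\ref{thm:main} follows from the next statement, applied
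with $2c=\min\{\nu^2,\alpha/4\}$.

\begin{theorem}\label{thm:cut}
Let $1/n\ll c$ and let $G$ be a regular digraph of order $n$ such that $B(G)$ is
$2c$-cut-dense. Then $G$ has a Hamilton decomposition. For fixed $c$, a deterministic
algorithm finds one in time polynomial in~$n$.
\end{theorem}

\begin{proof}
Choose rational constants such that $N$ is an even integer and
\[
1/n\ll\delta\ll\eta\ll\gamma\ll1/N\ll\eps\ll c.
\]
Let $r$ be the degree of $G$ and put $u:=r/N^2$. By Lemma~\ref{lem:findres}, $G$ contains a
reservoir $R$ with parameters $(N,u,\gamma,\delta)$. Let $(X_i,Y_i)$ be its cells. Put
$d:=4u-3\delta n$, so that all semidegrees of $R$ lie in $[d,d+6\delta n]$. Fix an integer $t$
with $d-2\eta n\le2t\le d-\eta n$. Then $0<2u-2\eta n\le t\le2u$.

For all $0\le i\le N$ and $1\le j\le t$ we choose an $(X_i,Y_i)$-absorber $A_{i,j}$ in $G$,
edge-disjoint from $R$ and from the absorbers chosen before it. Lemma~\ref{lem:abs} allows us
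to do so. Indeed, $|X_i|\le3n/N\le\eps n$, and the edges to be avoided form a digraph whose
semidegrees are at most $5u+3(N+1)t\le7n/N\le\eps n$. Let $A$ be the union of all the
$A_{i,j}$. Each vertex lies in exactly two of the $X_i$ and exactly two of the $Y_i$, so (A1)
implies that $A$ is regular of degree $3(N+1)t-2t$.

Hence $G\setminus A$ is regular, and it contains~$R$. Apply Lemma~\ref{lem:cover} to
$G\setminus A$, with $6\delta$, $\gamma$ and $2t$ in place of $\delta$, $c$ and~$s$. This
gives edge-disjoint Hamilton cycles whose removal from $G\setminus A$ leaves a $2t$-regular
digraph $R'\subseteq R$. Lemma~\ref{lem:split} decomposes $R'$ into perfect matchings
$M_{i,j}$ from $X_i$ to~$Y_i$. By (A2), each $A_{i,j}\cup M_{i,j}$ has a Hamilton
decomposition. All these cycles together form a Hamilton decomposition of~$G$.

Finally, we consider the running time. The only random choices occur in
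Lemmas~\ref{lem:cover} and~\ref{lem:findres}, and Lemma~\ref{lem:random} makes them
deterministically. The tour in Lemma~\ref{lem:repair} differs from the given one in boundedly
many edges, so it can be found by exhaustive search. The same is true of each connecting path
in Corollary~\ref{cor:order} and each switch in Lemma~\ref{lem:abs}. We perform $O(n^2)$ such
searches. All remaining steps are greedy procedures, maximum flow computations or edge
colourings of bipartite graphs, and these take polynomial time.
\end{proof}

\section{Proof of Theorem~\ref{thm:orient}}\label{sec:orient}

Theorem~\ref{thm:orient} follows from Theorem~\ref{thm:cut} and the next lemma, whose proof
adapts the counting in~\cite[Lemma~13.1]{KO} to the regular case.

\begin{lemma}
If $G$ is an $r$-regular oriented graph with $r\ge(3/8+\eps)n$, where $\eps>0$, then $B(G)$ is
$c$-cut-dense for $c:=\eps/20$.
\end{lemma}

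\begin{proof}
Since $r<n/2$, we have $c<1/160$. Suppose that $U=S^+\cup T^-$ satisfies $|U|\le n$ and
\[
e_G(S,\ov T)+e_G(\ov S,T)<cn|U|\le cn^2.
\]
Then $|U|>n/4$, as otherwise each vertex of $U$ has at least $n/8$ neighbours outside~$U$.
Since $r(|S|-|T|)=e_G(S,\ov T)-e_G(\ov S,T)$, we have $|S|=|T|\pm3cn$. So $|S|\ge n/9$ and
$|T|\le n/2+2cn$. Moreover $r|S|\le|S||T|+cn^2$, which gives $|T|\ge r-9cn\ge3n/8$.

Put $K:=T\setminus S$ and $L:=T\cap S$. Fewer than $cn^2$ edges lie inside $K$, and $G$ is
oriented, so $2r|K|\le2cn^2+|K|(n-|K|)$. If $|K|>n/4$, this yields $r\le3n/8+4cn$, which is
false. Hence $|K|\le n/4$ and $|L|\ge n/8$. Counting the edges with tail in $L$ gives
$r|L|\le|L|^2/2+|L||K|+cn^2$. Thus
\[
r\le\frac{|T|+|K|}{2}+8cn\le\frac{3n}{8}+9cn,
\]
contrary to our assumption on~$r$.
\end{proof}

\end{document}
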